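\documentclass[10pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\mcH}{\mathscr H}
\newcommand{\scl}{\mathrm{sc}}
\newcommand{\oP}{o_{\PP}(1)}
\newcommand{\ophi}{o_\phi(1)}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

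\begin{document}

\title[Saturation of May's bound]{Saturation of May's bound by the Lotka-Volterra SDE with a large random interaction matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Lotka-Volterra stochastic differential equation for $n$ species whose symmetric random interactions have variance $\kappa^2/n$. By May's bound, a stable community contains at most a fraction $1/(4\kappa^2)$ of the species. Biroli, Bunin and Cammarota predicted that throughout the glassy phase $\kappa>1/\sqrt2$, the dynamics drives the ecosystem exactly to this bound. We prove this prediction, letting first $n\to\infty$, then time tend to infinity, and finally the immigration rate and the demographic noise vanish. In this limit, the abundances form an approximate uninvadable equilibrium, the fraction of surviving species is $1/(4\kappa^2)$, and the spectral distribution of their stability matrix is a semicircle whose edge is at zero. The result is not restricted to Gaussian interactions. Its main ingredient is a rigidity theorem: an approximate equilibrium that depends in a Lipschitz way on the interactions and lies strictly below May's bound must solve the replica symmetric equations.
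\end{abstract}

\maketitle

\section{Introduction}

Consider a pool of $n$ species whose abundances $x_t\in\RR_+^n$ obey the Lotka-Volterra (LV) Stochastic Differential Equation (SDE)
\begin{equation}\label{eds}
dx_t=x_t\left(1+(\Sigma-I)x_t\right)dt+\phi\,dt+\sqrt{2Tx_t}\,dB_t .
\end{equation}
Products and functions of vectors are taken entrywise, and scalars are identified with constant vectors. Here $\phi>0$ is the immigration rate, $T>0$ is the strength of the demographic noise, and $B$ is a standard Brownian motion in $\RR^n$. The interaction matrix is
\begin{equation}\label{goe}
\Sigma=\kappa J+\alpha\frac{11^\top}{n},\qquad J=\frac{W}{\sqrt n},
\end{equation}
where $\kappa>0$, $\alpha\in\RR$, and $W$ is drawn from the Gaussian Orthogonal Ensemble (GOE), with variance $1$ off the diagonal and $2$ on it.

When $\phi$ and $T$ are small, many species become very rare, and the others form a community $S\subset[n]$. A basic problem of theoretical ecology is to find its \emph{diversity} $|S|/n$. The stability of the community is governed by the principal submatrix $I-\Sigma_S$, whose spectral distribution is a semicircle with left edge $1-2\kappa\sqrt{|S|/n}$. Stability therefore requires, for large $n$, that
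\begin{equation}\label{may}
\frac{|S|}{n}\le\frac1{4\kappa^2}.
\end{equation}
This is May's bound \cite{may} for symmetric interactions. It does not say which community the dynamics produces.

The physics literature gives the following answer. For $\kappa<1/\sqrt2$ there is one equilibrium, described by replica symmetric (or cavity) equations, and \eqref{may} is strict. At $\kappa=1/\sqrt2$ the model enters a glassy phase with many equilibria \cite{die-opp,bun}. The main prediction of Biroli, Bunin and Cammarota \cite[Eq.~(3)]{bbc}, based on replica computations and on simulations, is that in this entire phase the communities reached by the dynamics satisfy \eqref{may} \emph{with equality}. The ecosystem thus places itself at the edge of stability, although no parameter has been tuned.

On the mathematical side, Akjouj, Hachem, Ma\"ida and Najim \cite{ahmn} justified the cavity description of the abundances for $\kappa<1/2$, where $I-\Sigma$ is positive definite. Gueddari and Hachem \cite{gue-hac}, whose paper is our starting point, went beyond this convex regime. They showed that \eqref{eds} is well posed, identified its invariant distribution, and expressed the limiting free energy by a Parisi formula. These results leave open the diversity and the stability of the communities in the glassy phase.

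In this paper we prove the prediction of \cite{bbc} for the dynamics \eqref{eds}. Our main result, Theorem~\ref{main}, holds for every $\kappa\ge1/\sqrt2$, under a condition on $\alpha$ that excludes unbounded growth. It shows that
\[
\frac1n\#\{i:x_{t,i}>\theta\}\longrightarrow\frac1{4\kappa^2}
\]
as $n\to\infty$, then $t\to\infty$, then $\phi,T\to0$, and finally $\theta\to0$. The limit depends neither on $\alpha$ nor on the initial distribution.

The two inequalities have different origins. For the upper bound, we use that the law of $x_t$ has a small Fisher information relative to the invariant distribution after a time that does not depend on $n$. This notion of local stationarity is familiar in the theory of sampling \cite{bce,lmr}. An integration by parts then rules out a positive fraction of unstable directions.

The lower bound is the heart of the matter, since one has to explain why the dynamics does not stop in a strictly stable state. The closest work is that of Huang and Sellke \cite{hua-sel}, see also \cite{sel}. They proved that the Langevin dynamics of a spherical spin glass without external field finds no strictly stable well in bounded time. We borrow their idea of following correlated copies of the system and of using concentration to discard outlier directions. Their proof relies on the orthogonality of independent runs, and they leave open the case of a nonzero field. In the LV model the growth rates act as a field, and strictly stable states are indeed reached when $\kappa$ is small, so a proof has to detect the threshold $1/\sqrt2$. We show that a strictly stable state which is reachable responds linearly to a perturbation of $J$. An exchangeable pair argument in the manner of Stein \cite{ste} turns this response into the cavity equations, and these force $\kappa<1/\sqrt2$. This is Theorem~\ref{rigid}.

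Section~\ref{sec-eds} deals with the SDE for a fixed matrix $\Sigma$, and Section~\ref{sec-goe} with the random matrix \eqref{goe}. The results are stated in Section~\ref{sec-main} and proved in Sections~\ref{sec-prep}--\ref{sec-end}.

Vector norms are normalized: $\ps uv=n^{-1}\sum_iu_iv_i$, $\|u\|_p=\ps1{|u|^p}^{1/p}$ and $\|u\|=\|u\|_2$. For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\rm F}$ is the usual Frobenius norm. We write $u_\pm=\max(\pm u,0)$. An event holds with high probability (w.h.p.) if its probability tends to one as $n\to\infty$. The symbol $\oP$ denotes a scalar or a vector whose norm tends to zero in probability. The constants $C,c>0$ may vary between occurrences and never depend on $n$.

\section{Dissipation estimates for the LV SDE}\label{sec-eds}

Throughout the paper we fix $\gamma\in(0,1)$ and assume that
\[
0<\phi\le1,\qquad 0<T\le\gamma\phi .
\]
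The entries of $x_0$ are i.i.d., with a fixed bounded density supported by a compact subset of $(0,\infty)$. The objects $x_0$, $B$ and $W$ are independent.

In this section $\Sigma$ is a deterministic symmetric matrix such that
\begin{equation}\label{det}
\lambda_+^{\max}(\Sigma):=\max_{u\ge0,\ \|u\|=1}\ps u{\Sigma u}\le1-\eps_0,\qquad\|\Sigma\|\le C_0,
\end{equation}
for some $\eps_0,C_0>0$. The SDE then has a unique global strong solution \cite[Proposition~1]{gue-hac}. We denote by $\bE$ the expectation over $(x_0,B)$. Unless otherwise indicated, constants depend only on $\eps_0$, $C_0$, $\gamma$ and the initial density. Put
\[
z(x)=1+\Sigma x,\qquad g(x)=z(x)-x,
\]
and define the energy
\begin{equation}\label{H}
H(x)=\ps1x-\tfrac12\ps x{(I-\Sigma)x}=\tfrac12\ps1x+\tfrac12\ps x{g(x)} .
\end{equation}
We write $g_t=g(x_t)$. The generator is $\cA=\sum_i\big((x_ig_i+\phi)\partial_i+Tx_i\partial_i^2\big)$, and
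\begin{equation}\label{AH}
\big|\cA H(x)-\ps x{g^2}\big|\le C\phi(1+\|x\|).
\end{equation}
The next lemma is proved in Appendix~\ref{anx-mom}.

\begin{lemma}\label{mom}
The process stays in $(0,\infty)^n$. There is $b\in(0,1]$, depending only on $\gamma$, such that for all $t\ge0$,
\[
\bE\|x_t\|^4+\bE\ps1{(\phi/x_t)^b}\le C,\qquad\int_0^t\bE\ps1{(\phi/x_s)^{1+b}}\,ds\le C(1+t).
\]
Moreover, with probability at least $1-e^{-n/2}$, we have $\|x_s\|^2\le C(1+s)$ for all $s\ge0$.
\end{lemma}

Let $\mcH(x)=nH(x)+(\phi-T)\sum_i\log x_i$, so that $\nabla\mcH=g+(\phi-T)/x$, and let $G(dx)=\mathcal Z^{-1}e^{\mcH(x)/T}dx$ be the invariant distribution. We have
\[
\cA f=Te^{-\mcH/T}\sum_i\partial_i\big(x_ie^{\mcH/T}\partial_if\big).
\]
Thus $(x_t)$ is a nonexplosive diffusion on the open orthant, with smooth and locally elliptic coefficients, which is reversible with respect to $G$. The density $f_t$ of the law of $x_t$ with respect to $G$ is therefore bounded, and it is smooth and positive for $t>0$. The Fisher information per species is
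\[
\cI(t)=\bE\ps{x_t}{(\nabla\log f_t(x_t))^2}.
\]

\begin{proposition}\label{diss}
We have $\int_0^\infty\cI(t)\,dt\le C_{\phi,T}$. Suppose that $\cI(t)<\infty$, and let $v$ be a smooth vector field on $(0,\infty)^n$ such that $v_i/x_i$ and $\partial_iv_i$ are bounded by polynomials. Then, with all functions evaluated at $x_t$,
\begin{equation}\label{ibp}
\bE\Big[\ps v{\nabla\mcH}+\frac Tn\dv v\Big]\le T\big(\cI(t)\,\bE\ps{v^2}{1/x_t}\big)^{1/2}.
\end{equation}
In particular,
\begin{equation}\label{slow}
\bE\ps{x_t}{g_t^2}\le C\phi\,(1+\cI(t)).
\end{equation}
\end{proposition}

\begin{proof}
By de Bruijn's identity \cite[\S5.2]{bgl}, the relative entropy $\bE\log f_t(x_t)\ge0$ decreases at rate $nT\cI(t)$. Since $\mcH(x)\le\sum_i(2x_i-\eps_0x_i^2/2)$, we have $\log\mathcal Z\le C_{\phi,T}n$. The assumption on $x_0$ then bounds the initial entropy by $C_{\phi,T}n$, which gives the first claim.

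The function $v_if_te^{\mcH/T}$ vanishes as $x_i\to0$ and as $x_i\to\infty$, and its derivative in $x_i$ is integrable. Hence this derivative has integral zero. It follows that the left side of \eqref{ibp} equals $-T\bE\ps v{\nabla\log f_t}$, and \eqref{ibp} is the Cauchy-Schwarz inequality. For $v=xg$, it shows that $E=\bE\ps{x_t}{g_t^2}$ satisfies $E\le C\phi+T\sqrt{\cI(t)E}$. This implies \eqref{slow}.
\end{proof}

\section{Uniform bounds for the deformed GOE interaction matrix}\label{sec-goe}

From now on $\Sigma$ is given by \eqref{goe}, and constants may depend on $\kappa$ and $\alpha$. We assume that the model is \emph{realizable}:
\begin{equation}\label{R}\tag{R}
\text{there is $\eps_0>0$ such that $\lambda_+^{\max}(\Sigma)\le1-\eps_0$ w.h.p.}
\end{equation}
The Gaussian comparison bound of \cite[\S3]{gue-hac} gives \eqref{R} whenever the explicit quantity $\boldsymbol\lambda_+(\alpha,\kappa)$ defined there is less than one. For any $\kappa$, it holds as soon as $\alpha$ is negative enough, as one sees by applying \eqref{sparse} below to $\kappa J$.

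Let $\cE$ be the event on which \eqref{det} holds, $\|J\|\le3$, and $\max_i\sum_j\Sigma_{ij}^4\le C_0/n$. For $C_0$ large, $\cE$ has high probability. Outside $\cE$, we run the SDE with zero interactions, so that it is always defined.

The community selected by the dynamics depends on $J$, so we need estimates that hold for all subsets of species at once. Recall that a function of $J$ which is $L$-Lipschitz for $\|\cdot\|_{\rm F}$ has variance at most $2L^2/n$, and deviates from its mean by $u$ with probability at most $2e^{-nu^2/4L^2}$. Let $\scl_p$ be the semicircle law on $[-2\sqrt p,2\sqrt p]$, with $\scl_0=\delta_0$.

\begin{lemma}\label{semi}
For every continuous $r:\RR\to\RR$,
\[
\max_{S\subset[n]}\ \frac1n\sum_{i\in S}\Big|r(J_S)_{ii}-\int r\,d\scl_{|S|/n}\Big|=\oP .
\]
\end{lemma}

\begin{proof}
Since $\|J\|\le3$ w.h.p., we may assume that $r$ is bounded and Lipschitz. The mean $m_S=\EE\,r(J_S)_{ii}$ does not depend on $i\in S$. For a diagonal sign matrix $D$ indexed by $S$, the variable $n^{-1}\tr D(r(J_S)-m_SI)$ is centered and $Cn^{-1/2}$-Lipschitz. It exceeds $u$ with probability at most $2e^{-cn^2u^2}$. There are $3^n$ pairs $(S,D)$, so the claim holds with $m_S$ in place of the integral. By Wigner's theorem, $\frac{|S|}n|m_S-\int r\,d\scl_{|S|/n}|\to0$ uniformly in $S$.
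\end{proof}

Since $\Sigma_S-\kappa J_S$ has rank at most one, we deduce that, uniformly in $S$,
\begin{equation}\label{esd}
\frac1n\tr r(\Sigma_S)=\frac{|S|}n\int r(\kappa\lambda)\,\scl_{|S|/n}(d\lambda)+\oP .
\end{equation}
This justifies \eqref{may}. The matrix $J_S$ may still have outliers. The next lemma shows that a bounded number of vectors detects all of them, even after an arbitrary small set of species has been added to $S$.

\begin{lemma}\label{coer}
For every $\eta>0$ there are $\delta>0$ and an integer $k$ such that the following holds w.h.p. For each $S\subset[n]$ there is a set $\cV_S$ of fewer than $k$ unit vectors, measurable with respect to $J$, such that every $v$ with at most $\delta n$ nonzero entries outside $S$ satisfies
\[
\ps v{Jv}\le\big(2\sqrt{|S|/n}+\eta\big)\|v\|^2\qquad\text{or}\qquad\|v\|\le k\max_{w\in\cV_S}|\ps vw| .
\]
Moreover, w.h.p.,
\begin{equation}\label{sparse}
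\ps v{(I-\Sigma)v}\ge\tfrac12\|v\|^2-C\|v\|_1^2\qquad\text{for all }v\in\RR^n .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\delta$ so that $2\sqrt\delta\le\eta/2$ and $[n]$ has at most $e^{n\eta^2/64}$ subsets of size at most $\delta n$. Fix $S$ and $k$ such subsets $K_1,\dots,K_k$. Let $Z$ be the supremum of $\sum_j\ps{v_j}{Jv_j}$ over unit vectors $v_j$ supported by $S\cup K_j$ with $|\ps{v_i}{v_j}|\le1/k$ for $i\ne j$. The classical bound $\EE\lambda_{\max}(J_U)\le2\sqrt{|U|/n}$ gives $\EE Z\le k(2\sqrt{|S|/n}+\eta/2)$. Each of the sums is Gaussian, with variance
\[
\frac2n\sum_{i,j}\ps{v_i}{v_j}^2\le\frac{4k}n .
\]
By Gaussian concentration,
\begin{equation}\label{btis}
\PP\big[Z>k(2\sqrt{|S|/n}+\eta)\big]\le e^{-kn\eta^2/32}.
\end{equation}
For $k\ge64/\eta^2$, the sum of these probabilities over $S,K_1,\dots,K_k$ is at most $2^ne^{-n}$.

Call a unit vector $v$ bad for $S$ if it has at most $\delta n$ nonzero entries outside $S$ and violates the first alternative. We have shown that w.h.p.\ no $S$ admits $k$ bad vectors whose pairwise inner products are at most $1/k$ in absolute value. Let $\cV_S$ be a maximal family of bad vectors with this property, chosen greedily from a fixed countable set that is dense in the unit sphere of each coordinate subspace. By maximality and density, every bad $v$ satisfies $|\ps vw|\ge1/k$ for some $w\in\cV_S$.

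For \eqref{sparse}, use \eqref{btis} with $S=\emptyset$, $k=1$ and $\eta=1/(4\kappa)$. W.h.p., $\kappa\ps{v'}{Jv'}\le\|v'\|^2/4$ for all $v'$ with at most $\delta n$ nonzero entries. Write $v=v'+v''$, where $v'$ keeps the entries with $|v_i|>\|v\|_1/\delta$. Then $\|v''\|^2\le\|v\|_1^2/\delta$, and
\[
\ps v{\Sigma v}\le\tfrac14\|v\|^2+6\kappa\|v\|\|v''\|+|\alpha|\|v\|_1^2\le\tfrac12\|v\|^2+C\|v\|_1^2.\qedhere
\]
\end{proof}

When $\phi=T=0$, an uninvadable equilibrium is a vector $x\ge0$ with $xg(x)=0$ and $g(x)\le0$. Equivalently, $x=z(x)_+$. We call $x\in\RR^n$ an \emph{$\eps$-equilibrium} if
\[
\|x-z(x)_+\|\le\eps .
\]
On $\cE$, every $\eps$-equilibrium with $\eps\le1/2$ satisfies
\begin{equation}\label{size}
c\le\|x\|\le C .
\end{equation}
Indeed, $\|z_+\|^2=\ps{z_+}{1+\Sigma x}\le(1+C_0\eps)\|z_+\|+(1-\eps_0)\|z_+\|^2$ gives the upper bound, and $\|z_+-1\|\le C_0\|x\|$ gives the lower bound. Our last lemma says that few species are on the border between survival and extinction.

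\begin{lemma}\label{kink}
For every $\delta>0$ there is $\theta=\theta(\delta)>0$ such that w.h.p.\ every $\theta$-equilibrium $x$ satisfies $\#\{i:|z_i(x)|\le\theta\}\le\delta n$.
\end{lemma}

\begin{proof}
For each $S$, fix a $\theta$-net of $\{y\in\RR^S:\|y\|\le C\}$ with at most $(3C/\theta)^{|S|}$ points, where $C$ is as in \eqref{size}. On $\cE$, let $x$ be a $\theta$-equilibrium with $\theta$ small, and put $S=\{i:z_i(x)>\theta\}$ and $K=\{i:|z_i(x)|\le\theta\}$. Then $\|x-x\1_S\|\le2\theta$ and $\|g(x)\1_{S\cup K}\|\le2\theta$. So the net of $S$ contains a point $y$ with
\[
\|y\|\ge c,\qquad\|g(y)\1_{S\cup K}\|\le C\theta .
\]
For fixed $y$, the vector $g(y)$ is Gaussian with covariance $\kappa^2(\|y\|^2I+yy^\top/n)\succeq cI$. A Euclidean ball of radius $\sqrt n$ in $\RR^m$ has volume at most $(2\pi)^{m/2}e^{n/2}$. Hence, for fixed $(S,K,y)$, the displayed event has probability at most $C^n\theta^{|S|+|K|}$. The sum over $y$ and over $S,K$ with $|K|>\delta n$ is at most $(C\theta^\delta)^n$, which tends to zero if $\theta$ is small.
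\end{proof}

\section{Asymptotics of the diversity}\label{sec-main}

We first describe the limit $n\to\infty$ at a fixed time. A \emph{Lipschitz selection} with constant $L$ is a random vector $X(J,\Xi)\in\RR^n$, where $\Xi$ is a random element independent of $J$, such that
\[
\|X(J,\Xi)-X(J',\Xi)\|\le L\|J-J'\|_{\rm F}
\]
for all symmetric matrices $J,J'$ and all values of $\Xi$. The following proposition is proved in Appendix~\ref{anx-mf}.

\begin{proposition}\label{mf}
Assume \eqref{R} and fix $\phi,T,t$. The empirical distribution of the pairs $(x_{t,i},z_i(x_t))$ converges in probability, in the Wasserstein distance $W_2$, to a deterministic law $\mu_t=\mu_t^{\phi,T}$ on $\RR^2$. For every $\eps>0$ there are Lipschitz selections $y$, with a constant independent of $n$, such that $\limsup_n\PP[\|x_t-y\|>\eps]\le\eps$.
\end{proposition}

Here is the main result of the paper.

\begin{theorem}\label{main}
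Assume \eqref{R} and $\kappa\ge1/\sqrt2$. For every $\eps>0$ and every small enough $\theta>0$, there is $\phi_0>0$ with the following property. If $\phi\le\phi_0$ and $0<T\le\gamma\phi$, there is $t_0<\infty$ such that for each $t\ge t_0$, w.h.p.\ as $n\to\infty$, the state $x_t$ and the community $S=\{i:x_{t,i}>\theta\}$ satisfy:
\begin{enumerate}
\item[(i)] $x_t$ is an $\eps$-equilibrium;
\item[(ii)] $\displaystyle\Big|\frac{|S|}n-\frac1{4\kappa^2}\Big|\le\eps$;
\item[(iii)] the empirical spectral distribution of $I-\Sigma_S$ is within L\'evy distance $\eps$ of
\[
\varrho(d\lambda)=\frac2\pi\sqrt{\lambda(2-\lambda)}\,\1_{[0,2]}(\lambda)\,d\lambda .
\]
\end{enumerate}
\end{theorem}

The law $\varrho$ is the same in the whole phase. It satisfies $\int\lambda^{-1}d\varrho=2$ and $\int\lambda^{-2}d\varrho=\infty$, which are the values predicted in \cite{bbc} for the single species response and for the spin glass susceptibility.

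The lower bound in (ii) comes from a statement that is not tied to the SDE, and which applies to any way of assembling a community that is Lipschitz in the interactions.

\begin{theorem}\label{rigid}
Let $\kappa>0$ and assume \eqref{R}. Along a sequence $n\to\infty$, let $x$ be Lipschitz selections with constants $L_n=o(\sqrt n)$ such that $x-z(x)_+=\oP$. Assume that the empirical distribution of $z(x)$ converges weakly in probability to a deterministic law $\nu$, and put $p=\nu((0,\infty))$. If $4\kappa^2p<1$, then $\nu$ is the law of
\[
aY_+-Y_-,\qquad a=\frac2{1+\sqrt{1-4\kappa^2p}},
\]
where $Y$ is a nondegenerate Gaussian variable with positive mean. In particular, $p>1/2$ and $\kappa<1/\sqrt2$.
\end{theorem}

Gaussian interactions are not essential for Theorem~\ref{main}.

\begin{corollary}\label{univ}
Let $W$ be symmetric, with independent centered entries of bounded sub-Gaussian norm on and above the diagonal. Suppose that the entries above the diagonal have a common fixed law with variance one. If $\kappa\ge1/\sqrt2$ and \eqref{R} holds both for this ensemble and for the GOE, then the conclusions of Theorem~\ref{main} hold for this ensemble.
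\end{corollary}

Let us say what is not proved. The order of the limits matters: $t$ does not grow with $n$, and $T$ may be arbitrarily small but not zero. We do not claim that $x_t$ converges, and (iii) does not exclude a small fraction of negative eigenvalues. We also make no claim about the number of equilibria or the ground state. In particular, the question raised in \cite{gue-hac} of whether the Parisi measure has infinite support is not settled here.

\section{Proof of Theorem~\ref{main}: some preparation}\label{sec-prep}

Let $\cE'$ be the part of $\cE$ on which \eqref{sparse} holds. In this section and the next, we fix $\Sigma$ in $\cE'$ and put $\ell=\phi^{-1/4}$. We call a time $t$ \emph{quiet} if
\[
\int_t^{t+\ell}\cI(s)\,ds\le1 .
\]
The symbol $\ophi$ denotes a quantity that tends to zero with $\phi$, uniformly in $n$, $T$, $\Sigma$ and the times involved. The proof below is based on the classical device of averaging LV equations in time \cite{hof-sig}.

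\begin{proposition}\label{quiet}
If $t$ is quiet and $s\in[t,t+\ell]$, then
\[
\bE\|x_s-x_t\|^2+\bE\|x_t-z(x_t)_+\|^2=\ophi .
\]
\end{proposition}

\begin{proof}
All time integrals are over $[t,t+\ell]$. Let $\bar x=\ell^{-1}\int x_s\,ds$. Since $g$ is affine, $\bar g:=g(\bar x)=\ell^{-1}\int g_s\,ds$.

By \eqref{slow}, $\int\bE\ps{x_s}{g_s^2}ds\le C\phi\ell$. By Lemma~\ref{mom} and Cauchy-Schwarz, $\int\bE\ps{x_s}{|g_s|}ds\le C\ell\sqrt\phi$. The SDE then gives
\[
\bE\|x_s-x_t\|_1\le C\big(\ell\sqrt\phi+\phi\ell+\sqrt{T\ell}\big)=\ophi .
\]
With the fourth moment bound of Lemma~\ref{mom}, this yields $\bE\|x_s-\bar x\|_1^2=\ophi$. Put $Q_s=\ps{x_s-\bar x}{(I-\Sigma)(x_s-\bar x)}$. By \eqref{sparse},
\begin{equation}\label{Qlow}
\bE Q_s\ge\tfrac12\bE\|x_s-\bar x\|^2-\ophi .
\end{equation}

Next we bound $\bar g_+$. By It\^o's formula,
\[
\ell\bar g_i=\log x_{t+\ell,i}-\log x_{t,i}-N_i-(\phi-T)\int\frac{ds}{x_{s,i}},
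\]
where $N_i$ is a martingale increment with quadratic variation $[N_i]=2T\int ds/x_{s,i}$. As $T\le\gamma\phi$, the last two terms add up to at most $-N_i-c[N_i]$, which exceeds $u>0$ with probability at most $e^{-2cu}$. Lemma~\ref{mom} controls the logarithms, and we obtain
\begin{equation}\label{gplus}
\bE\|\bar g_+\|^2\le C\ell^{-2}(1+\log^2\phi)=\ophi .
\end{equation}

By \eqref{AH}, the function $s\mapsto\bE H(x_s)$ varies by at most $C\phi\ell$ on $[t,t+\ell]$. By \eqref{H}, its average is $\frac12\bE\ps1{\bar x}+\ophi$. On the other hand, expanding $H$ around $\bar x$ gives
\[
H(x_s)=\tfrac12\ps1{\bar x}+\ps{x_s}{\bar g}-\tfrac12\ps{\bar x}{\bar g}-\tfrac12Q_s .
\]
Hence, for every $s\in[t,t+\ell]$,
\begin{equation}\label{Qid}
\bE Q_s+\bE\ps{\bar x}{\bar g}=2\bE\ps{x_s}{\bar g}+\ophi .
\end{equation}
Averaging over $s$ and using \eqref{Qlow}, we get $\bE\ps{\bar x}{\bar g}\ge-\ophi$. By \eqref{gplus}, it follows that $\bE\ps{\bar x}{\bar g_-}=\ophi$. Again by \eqref{gplus}, the right side of \eqref{Qid} is at most $\ophi$. So $\bE Q_s\le\ophi$, and \eqref{Qlow} gives $\bE\|x_s-\bar x\|^2=\ophi$ for every $s$.

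Finally, $(\bar x-z(\bar x)_+)^2=\min(\bar x,-\bar g)^2\le\bar g_+^2+\bar x\bar g_-$ entrywise, so $\bE\|\bar x-z(\bar x)_+\|^2=\ophi$. The map $x\mapsto x-z(x)_+$ is Lipschitz, and the result follows.
\end{proof}

\section{Proof of Theorem~\ref{main}: upper bound}\label{sec-up}

\begin{proposition}\label{up}
Fix $\theta>0$. If $t$ is quiet and $S=\{i:x_{t,i}>\theta\}$, then
\[
\frac1n\bE\tr(\Sigma_S-I)_+^2=\ophi .
\]
\end{proposition}

\begin{proof}
Choose $s\in(t,t+\ell]$ with $\cI(s)\le1$. Let $\chi:\RR_+\to[0,1]$ be smooth, equal to $0$ on $[0,\theta/4]$ and to $1$ on $[\theta/2,\infty)$. Put
\[
D=\diag\chi(x),\qquad A=D(\Sigma-I)D .
\]
Given $\eta>0$, choose a polynomial $P$ with $\lambda_+\le P(\lambda)\le\lambda_++\eta$ for $|\lambda|\le C_0+1$. We apply \eqref{ibp} at time $s$ to
\[
v(x)=D\,P(A)\,D\,\nabla\mcH(x).
\]
Below, $C'$ may depend on $\theta$ and $P$. By \eqref{slow}, the vector $w=\1_{\{x\ge\theta/4\}}\nabla\mcH$ satisfies $\bE\|w\|^2\le C'\phi$ at time $s$. We have $\ps{v^2}{1/x}\le C'\|w\|^2$, and $\ps v{\nabla\mcH}\ge0$ because $P(A)\succeq0$. The factor $T$ thus cancels in \eqref{ibp}, which gives
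\[
n^{-1}\bE\dv v\le C'\sqrt\phi .
\]

We compute the divergence. The term in which $\nabla\mcH$ is differentiated is
\[
\tr\big(P(A)\,D\,\nabla^2\mcH\,D\big),\qquad\nabla^2\mcH=\Sigma-I-(\phi-T)\diag(x^{-2}).
\]
It differs from $\tr(AP(A))$ by at most $C'n\phi$. In each of the finitely many other terms, one factor $D$ is differentiated. Such a term has the form $\sum_i(M_1)_{ii}\chi'(x_i)(M_2\nabla\mcH)_i$, where $\|M_1\|,\|M_2\|\le C'$, and $M_2$ either is the identity or ends with a factor $D$. In both cases $\nabla\mcH$ can be replaced by $w$, so the term is bounded by $C'n\|w\|$. Therefore
\[
n^{-1}\bE\tr A_+^2\le C\eta+C'\sqrt\phi .
\]

Let $S'=\{i\in S:x_{s,i}\ge\theta/2\}$. Then $\Sigma_{S'}-I$ is a principal submatrix both of $A$ and of $\Sigma_S-I$. By interlacing,
\[
\tr(\Sigma_S-I)_+^2\le\tr A_+^2+C|S\setminus S'|,\qquad|S\setminus S'|\le4n\theta^{-2}\|x_s-x_t\|^2 .
\]
Since $\eta$ is arbitrary, Proposition~\ref{quiet} completes the proof.
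\end{proof}

\section{Proof of Theorem~\ref{rigid}: lower bound}\label{sec-low}

By Fubini's theorem, we can fix for each $n$ a value of $\Xi$ in such a way that both convergence assumptions still hold. So we write $x=X(J)$. By \eqref{size}, after composing $X$ with the projection onto a ball, we may assume that $\|X\|\le C$ everywhere. Since $L_n=o(\sqrt n)$, Lipschitz functions of $x$ have vanishing variance. Passing to a subsequence, we have in probability
\[
\|x\|^2\to q>0,\qquad\ps1x\to m\ge0 .
\]
Put $h=1+\alpha m$ and $z=z(x)$, so that $z=h+\kappa Jx+\oP$. Let $S=\{i:z_i>0\}$. Lemma~\ref{kink} shows that $\nu(\{0\})=0$, hence $|S|/n\to p$ in probability.

Since $2\kappa\sqrt p<1$, the function
\[
r(\lambda)=\big(1-\kappa\min(\lambda,2\sqrt p)\big)^{-1}
\]
is bounded and continuous. The formula for the Stieltjes transform of the semicircle law gives
\begin{equation}\label{a}
\int r\,d\scl_p=a\in[1,2),\qquad a=1+\kappa^2pa^2 .
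\end{equation}
Let $R$ be the matrix $r(J_S)$, extended by zero to an $n\times n$ matrix.

\subsection{Linear response}
Let $\tilde J$ be an independent copy of $J$, and define
\[
\xi=\kappa\tilde Jx,\qquad\dot x=R\xi,\qquad\dot z=\xi+\kappa J\dot x .
\]
Given $J$ with $\|J\|\le3$, these are centered Gaussian vectors whose covariances have bounded norm. In particular, $\|\dot x\|+\|\dot z\|_4\le C$ w.h.p. The function $1+\kappa\lambda r(\lambda)-r(\lambda)$ vanishes on the support of $\scl_p$. Applying Lemma~\ref{semi} to its square, we find
\begin{equation}\label{lin0}
\1_S\dot z-\dot x=\oP .
\end{equation}

For $|s|\le\pi/4$, let $J^s=J\cos s+\tilde J\sin s$ and $x^s=X(J^s)$. Let $z^s=1+\kappa J^sx^s+\alpha\ps1{x^s}$. The triple $(J^s,x^s,z^s)$ has the same law as $(J,x,z)$. Let $K=K(s)$ be the set of indices $i$ for which the indicators of $z_i>0$, $z_i^s>0$ and $z_i^{-s}>0$ are not all equal. We denote by $\omega$ a function, independent of $n$ and allowed to change between occurrences, with $\omega(\rho)\to0$ as $\rho\to0$.

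\begin{lemma}\label{resp}
There is $s_0>0$ such that for each fixed $s\in(0,s_0]$,
\begin{gather}
\|x^{\pm s}-x\|+\|z^{\pm s}-z\|+|K|/n\le\omega(s)+\oP,\label{resp1}\\
\|x^s-x^{-s}-2\dot x\sin s\|+\|z^s-z^{-s}-2\dot z\sin s\|\le s\,\omega(s)+\oP.\label{resp2}
\end{gather}
\end{lemma}

The point is that $s_0$ and $\omega$ do not depend on the Lipschitz constants $L_n$.

\begin{proof}
Let $d_n(s)=(\EE\|x^s-x^{-s}\|^2)^{1/2}$. The matrices $J^s$ and $J^{-s}$ have correlation $\cos2s$. The Hermite expansion of $X$ therefore gives $d_n(s)^2=\sum_jc_j(1-\cos^j2s)$, with summable $c_j\ge0$. So $d_n$ is continuous and nondecreasing on $[0,\pi/4]$, with $d_n(0)=0$. Also $\EE\|x^{\pm s}-x\|^2=d_n(s/2)^2$. By concentration, for any sequence $s=s_n\in[0,\pi/4]$,
\begin{equation}\label{conc}
\|x^s-x^{-s}\|=d_n(s)+\oP,\qquad\|x^{\pm s}-x\|\le d_n(s)+\oP .
\end{equation}
Let $w$ be a unit vector that is measurable with respect to $J$. Given $J$, the variable $\ps w{x^s-x^{-s}}$ is an odd and $2L_n$-Lipschitz function of $\tilde J$, and $\ps w{\dot x}$ is centered with variance at most $C/n$. Thus
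\begin{equation}\label{orth}
\ps w{x^s-x^{-s}}=\oP,\qquad\ps w{\dot x}=\oP .
\end{equation}

\emph{Step 1: an estimate for nearby copies.} Fix a small $\rho>0$, and let $s=s_n$ satisfy $s+d_n(s)\le\rho$. By \eqref{conc}, $\|z^{\pm s}-z\|\le C\rho+\oP$. If $i\in K$ and $|z_i|>\theta$, then $|z_i^s-z_i|>\theta$ or $|z_i^{-s}-z_i|>\theta$. So Lemma~\ref{kink} gives $|K|/n\le\delta+C\rho^2/\theta(\delta)^2+\oP$ for every $\delta>0$. Hence
\begin{equation}\label{Ksmall}
\|x^{\pm s}-x\|+\|z^{\pm s}-z\|+|K|/n\le\omega(\rho)+\oP .
\end{equation}
Define
\[
v=z^s_+-z^{-s}_+-2\dot x\sin s=x^s-x^{-s}-2\dot x\sin s+\oP .
\]
This vector is supported by $S\cup K$. We have
\[
z^s-z^{-s}=\kappa\cos s\,J(x^s-x^{-s})+\kappa\sin s\,\tilde J(x^s+x^{-s})+\alpha\ps1{x^s-x^{-s}} .
\]
By \eqref{conc} and \eqref{orth}, this can be written
\begin{equation}\label{dz}
z^s-z^{-s}=\kappa Jv+2\dot z\sin s+e,\qquad\|e\|\le Cs\rho+\oP .
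\end{equation}
Now $z^s_+-z^{-s}_+=\Theta(z^s-z^{-s})$ for a diagonal matrix $\Theta$ with entries in $[0,1]$, which agrees with $\1_S$ outside $K$. Therefore
\[
v=\kappa\Theta Jv+e',\qquad e'=2(\Theta\dot z-\dot x)\sin s+\Theta e .
\]
Since $\|\1_K\dot z\|\le(|K|/n)^{1/4}\|\dot z\|_4$, we get from \eqref{lin0} and \eqref{Ksmall} that $\|e'\|\le s\,\omega(\rho)+\oP$. The inequality $\Theta^2\preceq\Theta$ gives $\|v-e'\|^2\le\ps{v-e'}{\kappa Jv}$. So, w.h.p.,
\begin{equation}\label{mono}
\|v\|^2\le\kappa\ps v{Jv}+C\|e'\|\|v\| .
\end{equation}

Choose $\eta>0$ with $\kappa(2\sqrt p+2\eta)\le1-\eta$, and let $\delta,k$ be given by Lemma~\ref{coer}. By \eqref{Ksmall}, there is $\rho_0\in(0,\pi/4)$ such that $|K|\le\delta n$ w.h.p.\ whenever $\rho\le\rho_0$. That lemma then applies to $v$. Under its first alternative, \eqref{mono} gives $\eta\|v\|\le C\|e'\|$. Under the second, $\|v\|\le k\max_{w\in\cV_S}|\ps vw|$, and this is $\oP$ by \eqref{orth}, because $\cV_S$ depends on $J$ only. In both cases $\|v\|\le s\,\omega(\rho)+\oP$. With \eqref{dz}, we conclude that for $\rho\le\rho_0$,
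\begin{equation}\label{step1}
\|x^s-x^{-s}-2\dot x\sin s\|+\|z^s-z^{-s}-2\dot z\sin s\|\le s\,\omega(\rho)+\oP .
\end{equation}

\emph{Step 2: continuation.} By \eqref{conc} and \eqref{step1}, there is $C_1$ such that, along any subsequence,
\[
s_n+d_n(s_n)\le\rho_0\quad\Longrightarrow\quad d_n(s_n)\le C_1s_n+o(1).
\]
Put $s_0=\rho_0/(C_1+2)$. Suppose that $s_0+d_n(s_0)>\rho_0$ for infinitely many $n$. By continuity, for these $n$ there is $s_n\le s_0$ with $s_n+d_n(s_n)=\rho_0$. Then $\rho_0\le(C_1+1)s_0+o(1)$, which is false. Thus, for fixed $s\le s_0$ and large $n$, we have $s+d_n(s)\le\rho_0$, and then $s+d_n(s)\le(C_1+2)s$. The lemma follows from \eqref{Ksmall} and \eqref{step1} with $\rho=(C_1+2)s$.
\end{proof}

\subsection{The cavity equations}
Let $f:\RR\to\RR$ be Lipschitz, with a derivative that is Lipschitz on $(-\infty,0]$ and on $(0,\infty)$. Here $f'(0)$ is the left derivative. Since $\EE[\tilde J\mid J^{\pm s}]=\pm J^{\pm s}\sin s$, we have
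\[
\EE\ps{f(z^{\pm s})}{\tilde Jx^{\pm s}}=\pm\sin s\ \EE\ps{f(z)}{Jx}.
\]
Subtracting these identities gives
\begin{equation}\label{pair}
2\sin s\ \EE\ps{f(z)}{\kappa Jx}=\EE\ps{f(z^s)-f(z^{-s})}{\kappa\tilde Jx^s}+\EE\ps{\kappa\tilde Jf(z^{-s})}{x^s-x^{-s}}.
\end{equation}
Write $f(z^s)-f(z^{-s})=(f'(z)+\beta)(z^s-z^{-s})$. The vector $\beta$ has bounded entries, and $|\beta_i|\le C(|z_i^s-z_i|+|z_i^{-s}-z_i|)$ for $i\notin K$. So $\|\beta\|_4\le\omega(s)+\oP$ by \eqref{resp1}. With \eqref{resp2} and the bound on $\|\dot z\|_4$, we obtain
\[
\|f(z^s)-f(z^{-s})-2f'(z)\dot z\sin s\|\le s\,\omega(s)+\oP .
\]
We insert this estimate and Lemma~\ref{resp} in \eqref{pair}. All the terms are bounded by a polynomial in $\|J\|+\|\tilde J\|$, so they are uniformly integrable. Dividing by $2\sin s$, and letting $n\to\infty$ and then $s\to0$, we find
\begin{equation}\label{stein0}
\EE\ps{f(z)}{z-h}=\EE\ps{f'(z)\dot z}{\xi}+\EE\ps{\kappa\tilde Jf(z)}{R\xi}+o(1).
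\end{equation}

For deterministic vectors $u,u'$ and a deterministic matrix $M$,
\[
\EE\ps{\tilde Ju}{M\tilde Ju'}=\ps u{u'}\frac{\tr M}n+\frac{\ps{u'}{Mu}}n .
\]
We use this conditionally on $J$, with $M=\diag(f'(z))(I+\kappa JR)$ and with $M=R$. The diagonal entries of $I+\kappa JR$ are equal to $1$ outside $S$. By Lemma~\ref{semi} and \eqref{a}, those in $S$ are equal to $a$ up to an error that vanishes in $\|\cdot\|_1$, and $n^{-1}\tr R\to pa$. Thus \eqref{stein0} becomes
\[
\EE\ps{f(z)}{z-h-\kappa^2pa\,x}=\kappa^2q\,\EE\ps{f'(z)}{a\1_S+\1_{S^c}}+o(1).
\]
Put $y=z_+/a-z_-$. By \eqref{a}, $\kappa^2pa=1-1/a$, so $z-\kappa^2pa\,x=y+\oP$. Taking $f(z)=F(y)$, we arrive at
\begin{equation}\label{stein}
\EE\ps{F(y)}{y-h}=\kappa^2q\,\EE\ps1{F'(y)}+o(1),
\end{equation}
both for $F\in C_c^\infty(\RR)$ and for $F(y)=y_+$.

Let $Z$ have law $\nu$ and let $Y=Z_+/a-Z_-$, so that $Z=aY_+-Y_-$. For $F\in C_c^\infty(\RR)$, \eqref{stein} gives $\EE F(Y)(Y-h)=\kappa^2q\,\EE F'(Y)$. Hence $Y$ is Gaussian with mean $h$ and variance $\kappa^2q>0$. For $F(y)=y_+$, we have $y_+=x/a+\oP$, and \eqref{stein} gives $q/a^2-hm/a=\kappa^2qp$. By \eqref{a}, this reads
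\[
hm=\frac{q(2-a)}a>0 .
\]
Since $m\ge0$, we get $h>0$. So $p=\PP[Y>0]>1/2$, and $\kappa^2<1/(4p)<1/2$. Theorem~\ref{rigid} is proved.

\section{Proof of Theorem~\ref{main} and Corollary~\ref{univ}: conclusion}\label{sec-end}

\subsection{Choice of $t_0$}
Fix $\phi$ and $T$. By Proposition~\ref{diss}, the measures $\EE[\1_{\cE'}\cI(t)]\,dt$ on $\RR_+$ have masses bounded uniformly in $n$. Along a subsequence $\mathcal N(\phi,T)$, they converge vaguely to a finite measure. Choose $t_0=t_0(\phi,T)$ so that this measure gives mass less than $\phi$ to $[t_0,\infty)$. By Markov's inequality, for every $t\ge t_0$ and all large $n\in\mathcal N(\phi,T)$,
\begin{equation}\label{pquiet}
\PP[\cE'\text{ holds and $t$ is quiet}]\ge1-2\phi .
\end{equation}
The passage to a subsequence is harmless, since $\mu_t$ is a limit along all integers.

\subsection{The limit points of $\mu_t$}
Take any sequence $(\phi_k,T_k,t_k)$ with $\phi_k\to0$, $0<T_k\le\gamma\phi_k$ and $t_k\ge t_0(\phi_k,T_k)$. Let $(X_k,Z_k)$ have law $\mu_{t_k}^{\phi_k,T_k}$. We claim that $\EE(X_k-(Z_k)_+)^2\to0$, that the $Z_k$ are tight, and that each of their limit points $Z$ satisfies
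\begin{equation}\label{claim}
\PP[Z>0]=\frac1{4\kappa^2},\qquad\PP[|Z|<\theta(\delta)]\le\delta\quad\text{for all }\delta>0,
\end{equation}
where $\theta(\delta)$ is given by Lemma~\ref{kink}.

By Proposition~\ref{mf}, we can choose an increasing sequence $n_k\in\mathcal N(\phi_k,T_k)$ such that, in dimension $n_k$, \eqref{pquiet} holds at time $t_k$, and with probability at least $1-3/k$:
\begin{itemize}
\item the empirical distribution of $(x_{t_k},z(x_{t_k}))$ is within $W_2$-distance $1/k$ of the law of $(X_k,Z_k)$;
\item $x_{t_k}$ is within distance $1/k$ of a given Lipschitz selection with constant at most $\sqrt{n_k}/k$.
\end{itemize}
We now argue along $(n_k)$. By Proposition~\ref{quiet}, $x_{t_k}-z(x_{t_k})_+=\oP$. This gives $\EE(X_k-(Z_k)_+)^2\to0$. Tightness follows from \eqref{size}, and the second part of \eqref{claim} from Lemma~\ref{kink}. Pass to a subsequence along which $(X_k,Z_k)$ converges in law to $(Z_+,Z)$.

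The Lipschitz selections satisfy the assumptions of Theorem~\ref{rigid}, with $\nu$ the law of $Z$. As $\kappa\ge1/\sqrt2$, that theorem gives $\PP[Z>0]\ge1/(4\kappa^2)$.

Conversely, fix $\theta>0$ and let $S=\{i:x_{t_k,i}>\theta\}$. By Proposition~\ref{up} and \eqref{esd}, we have $\psi(|S|/n)=\oP$, where
\[
\psi(p)=p\int(\kappa\lambda-1)_+^2\,\scl_p(d\lambda).
\]
The function $\psi$ is continuous, and it is positive for $p>1/(4\kappa^2)$. So $|S|/n\le1/(4\kappa^2)+\oP$, and therefore $\PP[Z>\theta]\le1/(4\kappa^2)$. Letting $\theta\to0$ proves the claim.

\subsection{End of the proof of Theorem~\ref{main}}
Let $\eps>0$ and $\theta<\theta(\eps/4)$. By \eqref{claim}, for every limit point, $\PP[Z>\theta]$ and $\PP[Z\ge\theta]$ are within $\eps/4$ of $1/(4\kappa^2)$. The sequence $(\phi_k,T_k,t_k)$ was arbitrary. Hence there is $\phi_0>0$ such that, for $\phi\le\phi_0$ and $t\ge t_0(\phi,T)$, a pair $(X,Z)$ with law $\mu_t$ satisfies
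\begin{equation}\label{final}
\EE(X-Z_+)^2\le\frac{\eps^2}4,\qquad\frac1{4\kappa^2}-\frac\eps2\le\PP[X>\theta]\le\PP[X\ge\theta]\le\frac1{4\kappa^2}+\frac\eps2 .
\end{equation}
Statements (i) and (ii) now follow from Proposition~\ref{mf}. The image of $\scl_{1/(4\kappa^2)}$ under $\lambda\mapsto1-\kappa\lambda$ is $\varrho$. So (iii) follows from \eqref{esd} and from (ii) applied with a smaller $\eps$. \qed

\subsection{Proof of Corollary~\ref{univ}}
Appendix~\ref{anx-mf} proves Proposition~\ref{mf} for both ensembles, with the same $\mu_t$. Thus (i) and (ii) follow from \eqref{final}. For (iii) we need \eqref{esd}, and it is enough to treat convex Lipschitz functions $r$. If the entries of $W$ are bounded, then $n^{-1}\tr r(J_S)$ deviates from its mean by a fixed $u>0$ with probability at most $Ce^{-c_un^2}$ \cite{gui-zei}. A union bound over $S$ and Wigner's theorem give \eqref{esd}. In general, truncating, centering and rescaling the entries produces a matrix $J'$ of this type for which $n^{-1/2}\|J-J'\|_{\rm F}$ is w.h.p.\ as small as we wish. By the Hoffman-Wielandt inequality, this quantity controls the change in $n^{-1}\tr r(J_S)$ uniformly in $S$. \qed

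\appendix

\section{Proof of Lemma~\ref{mom}}\label{anx-mom}

By \eqref{det}, we can choose $C$ so that $U=C-H$ satisfies $U\ge2$ and $U\asymp1+\|x\|^2$ on $\RR_+^n$. Since $\ps xg\le\|x\|-\eps_0\|x\|^2$, Cauchy-Schwarz gives
\[
\ps x{g^2}\ge\frac{\ps xg^2}{\ps1x}\ge\|x\|(\eps_0\|x\|-1)_+^2 .
\]
With \eqref{AH}, it follows that
\begin{equation}\label{lyap}
\cA U\le C-cU-\tfrac12\ps x{g^2}.
\end{equation}
The martingale part $M$ of $U(x_t)$ has quadratic variation $[M]_t=\frac{2T}n\int_0^t\ps{x_s}{g_s^2}ds$. Hence $\cA U^2\le2U(C-cU)$, and the usual localization gives $\sup_t\bE\|x_t\|^4\le C$. By \eqref{lyap} we also have $U(x_s)\le U(x_0)+Cs+M_s-\frac n{4T}[M]_s$. The supremum over $s$ of $M_s-\frac n{4T}[M]_s$ exceeds $1$ with probability at most $e^{-n/2T}\le e^{-n/2}$. This proves the last assertion.

Choose $b\in(0,1]$ with $(1+b)\gamma<1$, and let $V_i=(\phi/x_i)^b$. By Young's inequality,
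\[
\cA V_i=-bV_ig_i-b\Big(1-\frac{(1+b)T}\phi\Big)V_i^{1+1/b}\le C|g_i|^{1+b}-cV_i^{1+1/b}.
\]
We have $\sup_t\bE\ps1{|g_t|^{1+b}}\le C$. Stopping the process when it leaves a compact subset of $(0,\infty)^n$, we first deduce that the boundary is never reached. The two remaining bounds follow from Fatou's lemma, applied with the functions $e^{ct}\ps1V$ and $\ps1V$. \qed

\section{Proof of Proposition~\ref{mf}}\label{anx-mf}

Here $W$ is either a GOE matrix or a matrix as in Corollary~\ref{univ}, and constants may depend on $\phi,T,t$. As in \cite{ccm}, we compare the dynamics with a discrete iteration. We use the following known result on general first order methods.

\begin{proposition}[\cite{cmw,mon-wu,han}]\label{gfom}
Let $\Xi_1,\dots,\Xi_n$ be i.i.d.\ vectors with a fixed sub-Gaussian law on $\RR^d$, independent of $J$. Let $F_1,\dots,F_k$ be fixed Lipschitz functions, applied row by row, and set $w^j=JF_j(\Xi,w^1,\dots,w^{j-1})$. Then the empirical distribution of $(\Xi_i,w_i^1,\dots,w_i^k)$ converges in probability, in $W_2$, to a deterministic law. This law is the same for all the ensembles considered here.
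\end{proposition}

For the GOE this is state evolution, and universality follows from \cite[Theorem~2.1]{han}. The smoothness of the $F_j$ and the matching of the diagonal variances assumed there are immaterial. Indeed, Lipschitz functions are uniform limits of smooth ones, and the diagonal of $J$ has norm $\oP$.

The drift of \eqref{eds} is not globally Lipschitz, so we need tail bounds. On $\cE$, let $\tau$ be the first time at which $\|x_s\|\ge\Lambda$, and put $\tau=0$ outside $\cE$. By Lemma~\ref{mom}, we can fix $\Lambda$ so that $\tau>t$ w.h.p. We take $n$ large enough that $|\Sigma_{ii}|\le1/2$ on $\cE$. The next proof uses a change of measure, a tool that is classical in spin glass dynamics \cite{ben-gui}.

\begin{lemma}\label{tail}
For every $i$,
\[
\EE\int_0^{t\wedge\tau}\exp\big(c(x_{s,i}^2+g_{s,i}^2)\big)ds\le C,\qquad\EE\,x_{t\wedge\tau,i}^4\le C .
\]
\end{lemma}

\begin{proof}
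Let $\zeta_s=\sum_{j\ne i}\Sigma_{ij}x_{s,j}$ and
\[
M_s=\sum_{j\ne i}\int_0^{s\wedge\tau}\Sigma_{ji}x_{u,i}\sqrt{x_{u,j}/2T}\,dB_{u,j}.
\]
Before time $\tau$, we have $\sum_j\Sigma_{ji}^2x_j\le(n\sum_j\Sigma_{ji}^4)^{1/2}\|x\|\le C$. Thus $[M]_s\le C\int_0^{s\wedge\tau}x_{u,i}^2\,du$, which is bounded for fixed $n$. Define $d\QQ=e^{-M_t-[M]_t/2}d\PP$.

By Girsanov's theorem, $(W,x_0)$ keeps its law under $\QQ$. Moreover, up to time $t\wedge\tau$, the species $j\ne i$ solve the SDE from which species $i$ has been removed, driven by a Brownian motion independent of $(W,x_0)$. By pathwise uniqueness, they coincide until that time with the maximal strong solution of this reduced system, which is $\QQ$-independent of the $i$th row of $W$. Conditioning on that solution, we get $\EE_\QQ[e^{2c\zeta_s^2}\1_{s<\tau}]\le C$ for $s\le t$. By Cauchy-Schwarz,
\[
\EE\big[e^{c\zeta_s^2-[M]_s/2}\1_{s<\tau}\big]\le\EE_\QQ\big[e^{2c\zeta_s^2}\1_{s<\tau}\big]^{1/2}\ \EE\big[e^{M_s-[M]_s/2}\big]^{1/2}\le C .
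\]
Hence there are variables $E_s\ge0$ with $\EE e^{E_s}\le C$ such that
\begin{equation}\label{t1}
\zeta_s^2\le CE_s+C\int_0^sx_{u,i}^2\,du\qquad\text{on }\{s<\tau\}.
\end{equation}

The drift of $x_i$ is at most $x_i(1+|\zeta|)-x_i^2/2+1$. Its martingale part $N$ satisfies $N_s\le E+T\int_0^sx_{u,i}\,du$, where $E=\sup_s(N_s-[N]_s/2)$ obeys $\PP[E>r]\le e^{-r}$. Since $x_{s,i}\ge0$, it follows that
\begin{equation}\label{t2}
\int_0^sx_{u,i}^2\,du\le C\Big(1+E+\int_0^s\zeta_u^2\,du\Big)\qquad\text{on }\{s<\tau\}.
\end{equation}
Let $m_k(s)$ be the $L^k(\PP)$ norm of $\zeta_s^2\1_{s<\tau}$. By \eqref{t1} and \eqref{t2}, $m_k(s)\le Ck+C\int_0^sm_k(u)\,du$. Gr\"onwall's lemma gives $m_k(s)\le Ck$ for all $k\ge1$ and $s\le t$.

Finally, on $\cE$,
\[
\cA x_i^k\le k\Big(x_i^k(1+|\zeta|)+kx_i^{k-1}-\tfrac12x_i^{k+1}\Big)\le k\Big(\big(C|\zeta|+C\sqrt k\big)^{k+1}-\tfrac14x_i^{k+1}\Big).
\]
Therefore $\EE x_{t\wedge\tau,i}^k+\EE\int_0^{t\wedge\tau}x_{s,i}^{k+1}ds\le(Ck)^{(k+1)/2}$. As $|g_i|\le1+|\zeta|+2x_i$, the lemma follows by expanding the exponential.
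\end{proof}

We now prove Proposition~\ref{mf}. The process $u_s=\sqrt{x_s}$ has additive noise:
\[
du_s=\Big(\tfrac12u_sg_s+\frac{c_0}{u_s}\Big)ds+\sqrt{T/2}\,dB_s,\qquad c_0=\frac\phi2-\frac T4>0 .
\]
For $L\ge1$, let $\hat v$ be the entrywise projection of $v$ onto $[0,\sqrt L]$, and let $[\,\cdot\,]_L$ be the entrywise projection onto $[-L,L]$. The map $b_L(v)=\frac12\hat v\,[g(\hat v^2)]_L$ is $CL$-Lipschitz when $\|J\|\le3$. For $\delta>0$, let $v_s$ solve
\begin{equation}\label{trunc}
dv_s=\Big(b_L(v_s)+\frac{c_0}{v_s\vee\delta}\Big)ds+\sqrt{T/2}\,dB_s,\qquad v_0=u_0 .
\end{equation}
The function $v\mapsto c_0/(v\vee\delta)$ is nonincreasing. Hence, on $\cE$ and for almost every $s$,
\[
\frac d{ds}\|u_s-v_s\|\le CL\|u_s-v_s\|+\|\tfrac12u_sg_s-b_L(u_s)\|+c_0\|u_s^{-1}\1_{u_s<\delta}\| .
\]
The second term on the right is at most $\|u_sg_s\1_{x_s\vee|g_s|>L}\|+C\sqrt L\|(x_s-L)_+\|$. By Lemma~\ref{tail}, its integral over $[0,t\wedge\tau]$ has mean at most $Ce^{-cL^2}$. By Lemma~\ref{mom}, the same integral for the third term has mean at most $C\delta^b$. Gr\"onwall's lemma gives
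\[
\EE\big[\|u_t-v_t\|\1_{t<\tau}\big]\le Ce^{CL}\big(e^{-cL^2}+\delta^b\big).
\]
Since $\|x_t-\hat v_t^2\|\le2\sqrt L\|u_t-v_t\|+\|(x_t-L)_+\|$, the fourth moment bound of Lemma~\ref{tail} yields
\[
\EE\big[\|x_t-\hat v_t^2\|\1_{t<\tau}\big]\le Ce^{CL}\big(e^{-cL^2}+\delta^b\big)+C/L .
\]
This is as small as we wish if we take $L$ large and then $\delta$ small.

For these fixed $L$ and $\delta$, and for $\|J\|\le3$, the drift of \eqref{trunc} is bounded and Lipschitz in $(v,J)$, with constants independent of $n$. Its Euler scheme with $N$ steps therefore approximates $v_t$ with mean square error at most $C_{L,\delta}/N$. Let $y=\hat v^2$, where $v$ is the output of this scheme, run with $J$ replaced by its Frobenius projection onto the convex set $\{\|J\|\le3\}$. Then $y$ is a Lipschitz selection with a constant independent of $n$, where $\Xi$ consists of $u_0$ and the Brownian increments. For suitable $L,\delta,N$, we have $\limsup_n\PP[\|x_t-y\|>\eps]\le\eps$.

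W.h.p.\ the projection leaves $J$ unchanged. The scheme is then an iteration as in Proposition~\ref{gfom}, except for the scalars $\alpha\ps1{\hat v^2}$. By induction on the step, these converge in probability and can be replaced by their limits. So the empirical distribution of $(y,z(y))$ converges in probability, in $W_2$, to a deterministic law $\mu^\eps$. For small $\eps$ and $\eps'$, comparison with $x_t$ gives $W_2(\mu^\eps,\mu^{\eps'})\le C(\eps+\eps')$. Thus $\mu^\eps$ converges as $\eps\to0$ to a law $\mu_t$, which is the limit of the empirical distribution of $(x_t,z(x_t))$. Given two ensembles that satisfy \eqref{R}, we can use the same $L,\delta,N$ for both, so they have the same $\mu_t$. \qed

\end{document}
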